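\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Negative Curves on Elliptic Surfaces\\
and the Decoding of Mordell--Weil Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

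\begin{document}
\maketitle
\vspace{-3em}

\begin{abstract}
We give a polynomial-time list decoder for the narrow Mordell--Weil lattice
of an elliptic curve over a global function field, presented by a basis of
points. Its radius approaches $d/\sqrt2$, where $d$ is the designed minimum
distance. Using the Riemann--Roch theorem on the elliptic surface, we show
that all lattice points near the target are zeros of one function, which is
found by linear algebra. The method extends to full Mordell--Weil lattices
and to constant curves.

The result applies to the lattices of Elkies, Shioda, and Leterrier, which
set packing records in dimensions $80$, $104$, $128$, $162$, $256$, $486$,
$512$, and $1024$. For the family of Elkies we also compute a basis, so that
construction and decoding both take deterministic time polynomial in the
dimension.
\end{abstract}

\noindent\textbf{MSC (2020):} 11H31, 11H71, 11G05, 14J27, 94B35

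\section{Introduction}

The {\bf norm} of a vector in Euclidean space is its squared length. For a
lattice $\Lambda$ of rank $r$, let $\mu(\Lambda)$ be the least norm of a
nonzero vector. To {\bf list decode} $\Lambda$ to radius $\rho$ is to find,
for a given target $w$, the set
\[
\{P\in\Lambda:\|P-w\|\le\rho\}.
\]
The case $\rho^2=\mu(\Lambda)/4$ is {\bf bounded distance decoding}: it asks
which ball of the lattice packing contains $w$. By the bound of Rankin and
Johnson, the list has at most $2r$ elements whenever
\begin{equation}\label{eq:rankin}
\rho^2\le\mu(\Lambda)/2;
\end{equation}
see \cite[Section~2.1]{GP}. If $1/2$ is replaced by any larger constant, the
list can have superpolynomial size~\cite{Mic}.

For a general lattice, the known bounded distance decoders take exponential
time. Even with unlimited preprocessing, the known polynomial-time algorithms
reach only $\rho^2=O(\mu(\Lambda)\log r/r)$ \cite{LLM,DRS}. Efficient decoders
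are therefore designed for particular families. Micciancio and
Nicolosi~\cite{MN} gave a bounded distance decoder for the Barnes--Wall
lattices, and Grigorescu and Peikert~\cite{GP} list decoded them almost to
the minimum distance. Ducas and Pierrot~\cite{DP} decoded discrete logarithm
lattices. Mook and Peikert~\cite{MP} approached \eqref{eq:rankin} for the
Barnes--Sloane lattices, and related results hold for lattices from
Reed--Solomon and algebraic geometry codes~\cite{BP,KM}. All these lattices
are defined by congruences in an orthogonal frame, and their decoders use
those congruences.

Many of the densest known lattices in dimensions from about $80$ to $1000$
have a different origin. They are the {\bf Mordell--Weil lattices} of
Elkies~\cite{E1,E3} and Shioda~\cite{Sh2}, tabulated in the preface to the
third edition of~\cite{SPLAG}, and those of Leterrier~\cite{Let}. Their
vectors are points of an elliptic curve $E$ over a function field $K$, and
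the norm is the canonical height. If $\chi>0$ is the Euler characteristic of
the structure sheaf of the elliptic surface, the narrow lattice satisfies
\begin{equation}\label{eq:designed}
\mu\bigl(E(K)^0\bigr)\ge2\chi .
\end{equation}
We call $2\chi$ the {\bf designed norm}. The record densities are computed
from it. To our knowledge, the problem of decoding these lattices in
polynomial time has remained open since their construction in the early
1990s, even for a radius that is a small constant multiple of $\sqrt{\chi}$.

This paper solves that problem. Given a basis of points, we list decode
$E(K)^0$ in polynomial time to radius
\begin{equation}\label{eq:main}
\rho=(1-\varepsilon)\sqrt{\chi}
\end{equation}
(Theorems~\ref{thm:narrow} and~\ref{thm:general}). This approaches
\eqref{eq:rankin} with the designed norm in place of $\mu$, and it exceeds
the radius $\sqrt{\chi/2}$ of the balls in the record packings.

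The decoder is short. We approximate the target by $-T/N$, where $T$ is a
lattice point and $N$ is an integer of polynomial size. We then find a
nonzero function $f$ on $E$, with coefficients of small degree, such that
\[
\dv(f)\ge T-(N+1)O .
\]
Every nonzero lattice point near the target is a zero of $f$. The reason is
that a point $P$ is a curve of self-intersection $-\chi$ on the elliptic
surface, and the effective divisor $D$ determined by $f$ satisfies
\[
D\cdot P=\frac{D^2}{2N}+\frac N2\bigl(\|P+T/N\|^2-\chi\bigr).
\]
The first term can be made small. If $P$ is near $-T/N$, the intersection
number is negative, and so $P$ is a component of $D$.

Interpolation followed by root finding is the scheme of Guruswami and
Sudan~\cite{GS} and of Coppersmith's method; see~\cite{CH}. Auxiliary
functions that capture the small rational points of a curve also occur in
the work of Elkies~\cite{Enear} and of Ellenberg and Venkatesh~\cite{EV}.
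Our contribution is to turn a Euclidean ball in the Mordell--Weil lattice
into such an interpolation problem. For the extensions we use the weighted
multiplicities of Koetter and Vardy~\cite{KV}, an average over fibre
components in the spirit of Hindry and Silverman~\cite{HS}, and the partition
of points by their reductions used by Helfgott and Venkatesh~\cite{HV}.

For the three families above, bases of polynomial size exist. For Elkies's
lattices, of rank $2^{n+1}$, we construct one in polynomial time. These
lattices can then be decoded to squared radius $\chi+j$, for any fixed $j$,
with no precomputed data (Theorem~\ref{thm:elkies}).

Section~\ref{sec:prelim} recalls the geometry and the standard algorithms
that we need. Section~\ref{sec:decoders} gives the decoder, first over a
rational function field and then in general. Section~\ref{sec:dense} treats
the three dense families, and Section~\ref{sec:basis} constructs the bases in
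characteristic $2$. General references are \cite{SPLAG} for packings and
\cite{SS,Sil} for elliptic surfaces.

\section{Preliminaries}\label{sec:prelim}

Let $k$ be a finite field of characteristic $p$, let $X$ be a smooth
projective geometrically connected curve of genus $g$ over $k$, and put
$K=k(X)$. We fix an elliptic curve over $K$,
\begin{equation}\label{eq:weier}
E:\quad y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6 .
\end{equation}

\subsection{Elliptic Surfaces and Mordell--Weil Lattices}

Let $\pi\colon S\to X$ be the minimal regular model of $E$, and let $F$ be
the class of a geometric fibre. We identify a point $P\in E(K)$ with its
section of $\pi$, and write $O$ for the zero section. Put
$\chi=\chi(\mathcal O_S)$. The minimal discriminant has degree $12\chi$,
every section has $P^2=-\chi$, and the canonical class $K_S$ is numerically
$(2g-2+\chi)F$. If $D\cdot F=N>0$, then $(K_S-D)\cdot F<0$, so $h^2(D)=0$.
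The Riemann--Roch theorem then gives
\begin{equation}\label{eq:RR}
\dim_kH^0(S,D)\ge\chi+\frac{D^2-N(2g-2+\chi)}2 .
\end{equation}

The {\bf identity component} of a fibre is the component met by $O$. Let
$\mathcal R$ be the real vector space spanned by the other components of the
geometric fibres. There are at most $12\chi$ of them, each has
self-intersection $-2$, and $\langle U,V\rangle=-U\cdot V$ is positive
definite on $\mathcal R$. For $P\in E(K)$, define $\omega(P)\in\mathcal R$ by
\[
\langle\omega(P),U\rangle=P\cdot U\qquad(U\in\mathcal R).
\]
The {\bf height pairing} is given by Shioda's formula~\cite{Sh1}
\begin{equation}\label{eq:shioda}
\langle P,Q\rangle
=\chi+P\cdot O+Q\cdot O-P\cdot Q-\langle\omega(P),\omega(Q)\rangle .
\end{equation}
It is bilinear and positive definite on $E(K)\otimes\R$. The
{\bf Mordell--Weil lattice} is $E(K)$ modulo torsion. The {\bf narrow}
subgroup $E(K)^0$ consists of the points with $\omega(P)=0$, and
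\eqref{eq:designed} follows from \eqref{eq:shioda}.

We work in the orthogonal sum $W=(E(K)\otimes\R)\oplus\mathcal R$, and write
$\hat P=(P,\omega(P))$. Formula \eqref{eq:shioda} says that
$\langle\hat P,\hat Q\rangle=\chi+P\cdot O+Q\cdot O-P\cdot Q$. Expanding
$\|\hat P-\hat Q\|^2$, we obtain
\begin{equation}\label{eq:distance}
P\cdot Q=\tfrac12\|\hat P-\hat Q\|^2-\chi\qquad(P,Q\in E(K)).
\end{equation}

Let $v$ be a place of $K$. The part of $\omega(P)$ supported over $v$ depends
only on the class $\gamma$ of $P$ in the {\bf component group} at $v$. We
denote it by $\omega_v(\gamma)$, and define $c_v(\gamma)$ by
$\|\omega_v(\gamma)\|^2=\deg(v)\,c_v(\gamma)$. These are the usual correction
terms of the height. On a fibre of type $\mathrm I_m$ one has
$c_v(i)=i(m-i)/m$. The nonzero values are $1/2$, $2/3$, $4/3$, $3/2$ for the
types $\mathrm{III}$, $\mathrm{IV}$, $\mathrm{IV}^*$, $\mathrm{III}^*$, and
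$1$, $1+m/4$, $1+m/4$ for $\mathrm I_m^*$. If $P,Q$ have classes
$\gamma,\gamma'$, then
\begin{equation}\label{eq:translate}
\|\omega_v(\gamma)-\omega_v(\gamma')\|^2=\deg(v)\,c_v(\gamma-\gamma').
\end{equation}
Indeed, modulo whole fibres, $\omega_v(\gamma)-\omega_v(\gamma')$ is the
unique $\Q$-divisor $U$ over $v$ such that $P-Q+U$ is orthogonal to all
components over $v$. Translation by $-Q$ is an automorphism of $S$ and
preserves this description.

Finally, for $n=0,2,3,\ldots$, let $\psi_n$ be the monomial $x^iy^j$ with
$2i+3j=n$ and $j\le1$. The functions on $E$ whose only pole is at $O$, of
order at most $N+1$, are the sums
\begin{equation}\label{eq:f}
f=\sum_{n\le N+1}f_n\psi_n,\qquad f_n\in K .
\end{equation}
If \eqref{eq:weier} is minimal at $v$, then the order of $f$ along the
identity component over $v$ is $\min_nv(f_n)$. This holds because the
$\psi_n$ remain linearly independent on the reduction of the cubic, which is
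an integral curve.

\subsection{Computation in Function Fields}\label{subsec:comp}

The field $K$ is given as a finite separable extension of $k(t)$, and all
polynomials are written densely. A lattice $\Lambda\subseteq E(K)$ is given
by independent points $P_1,\ldots,P_r$ that generate it. We put
$H=\max_i\|P_i\|^2$. The target $w\in\Lambda\otimes\Q$ and the output vectors
are given by their coordinates in this basis.

By {\bf polynomial time} we mean deterministic time polynomial in the input
length and in $p$. The dependence on $p$ comes from factoring polynomials and
constructing irreducible polynomials over finite fields~\cite{Shoup}.

Divisors of functions, local expansions, and bases of Riemann--Roch spaces
$L(B)$ on $X$ are computable in polynomial time~\cite{Hess,Diem}. So are the
roots in $K$ of a monic polynomial. If its coefficients lie in $L(B)$ with
$B\ge0$, then its roots lie in $L(B)$. Reduction at a place of degree greater
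than $\deg B$ is injective on $L(B)$, so one factors the reduction and lifts
the roots by linear algebra. Applying this to the norm of $f$ in $K[x]$, and
then to \eqref{eq:weier}, we find all zeros in $E(K)$ of a nonzero function
\eqref{eq:f}.

Tate's algorithm \cite[IV.9]{Sil} gives local minimal equations, and
\cite{SilH} gives the numbers $c_v$. Hence \eqref{eq:shioda} is computable in
polynomial time. The difference between $\|P\|^2$ and $\deg x(P)$ is bounded
by a polynomial in the size of \eqref{eq:weier}. Thus $H$ is polynomially
bounded, and points of polynomially bounded norm have polynomial size.

\section{Decoders for Mordell--Weil Lattices}\label{sec:decoders}

\subsection{An Intersection Formula}

Let $N\ge1$ and $T\in E(K)$. Let $A$ be a divisor of degree $a$ on $X$, and
let $V\in\mathcal R$ be a Galois-invariant divisor with integer coefficients.
Put
\begin{equation}\label{eq:D}
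D=(N+1)O-T+\pi^*A-V,\qquad z=\frac{V-\hat T}{N}\in W .
\end{equation}
The first sum is a sum of divisors on $S$, and $D\cdot F=N$.

\begin{lemma}\label{lem:key}
With this notation,
\begin{equation}\label{eq:D2}
D^2=2Na-N\|\hat T\|^2-N^2\|z\|^2-N^2\chi ,
\end{equation}
and every $P\in E(K)$ satisfies
\begin{equation}\label{eq:key}
D\cdot P=\frac{D^2}{2N}+\frac N2\bigl(\|\hat P-z\|^2-\chi\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Put $c=a-\frac12\|\hat T\|^2-N\chi$. By \eqref{eq:distance} and the
definition of $\omega$,
\begin{align*}
D\cdot P
&=(N+1)\bigl(\tfrac12\|\hat P\|^2-\chi\bigr)
-\bigl(\tfrac12\|\hat P-\hat T\|^2-\chi\bigr)+a-\langle V,\hat P\rangle\\
&=\tfrac N2\|\hat P\|^2-N\langle z,\hat P\rangle+c .
\end{align*}
Also $D\cdot V=-\langle\hat T,V\rangle+\|V\|^2=N\langle z,V\rangle$. Taking
$P=O$ and $P=T$ above, we find
\begin{align*}
D^2&=(N+1)D\cdot O-D\cdot T+Na-D\cdot V\\
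&=Nc-\tfrac N2\|\hat T\|^2+N\langle z,\hat T-V\rangle+Na .
\end{align*}
This is \eqref{eq:D2}. It can be written as
$c=D^2/(2N)+\frac N2(\|z\|^2-\chi)$. Substituting this into the formula for
$D\cdot P$ gives \eqref{eq:key}.
\end{proof}

We choose $T$ by a standard greedy rounding.

\begin{lemma}\label{lem:round}
Let $w=\sum_iw_iP_i$ with $|w_i|\le1$. In time polynomial in the input and
$N$, one can compute a point $T\in\Lambda$ such that
$\|T+Nw\|^2\le rH/4$.
\end{lemma}

\begin{proof}
For $i=1,\ldots,r$, choose $n_i\in\{\lfloor Nw_i\rfloor,\lceil Nw_i\rceil\}$
so as to minimize the norm of $e_i=\sum_{j\le i}(n_j-Nw_j)P_j$. A random
choice of $n_i$ with mean $Nw_i$ has variance at most $1/4$, and would give
expected norm at most $\|e_{i-1}\|^2+H/4$. Hence $\|e_r\|^2\le rH/4$. Put
$T=-\sum_in_iP_i$. Since $|n_i|\le N$, this point is obtained by at most $Nr$
additions, and all partial sums have norm at most $N^2r^2H$.
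\end{proof}

\subsection{Narrow Lattices over a Rational Function Field}

Suppose that $K=k(t)$ and $\chi>0$, and that $a_i\in k[t]$ with
$\deg a_i\le i\chi$. Then \eqref{eq:weier} is minimal at every finite place,
and $x/t^{2\chi}$, $y/t^{3\chi}$ are minimal coordinates at infinity. The
curves of Section~\ref{sec:dense} are given in this form.

\begin{proposition}\label{prop:interp}
Let $T\in E(K)^0$ and $N\ge1$, and put
\[
a=\left\lfloor\frac{(N+1)\|T\|^2+(N^2+N-2)\chi}{2N}\right\rfloor .
\]
Then the following statements hold.
\begin{enumerate}
\item There is a nonzero function \eqref{eq:f} such that
\begin{equation}\label{eq:system}
f_n\in k[t],\qquad \deg f_n\le a-n\chi,\qquad f(T)=0 .
\end{equation}
If $T=O$, the last condition is to be read as $f_{N+1}=0$.
\item Every such function vanishes at every $P\in E(K)^0\setminus\{O\}$ with
\begin{equation}\label{eq:ball}
\|P+T/N\|^2<\Bigl(1-\frac1N+\frac2{N^2}\Bigr)\chi .
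\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Take $A=a\cdot\infty$ and $V=0$ in \eqref{eq:D}, so that $z=-T/N$. Minimal
coordinates are regular away from $O$ along the corresponding fibres of $S$.
Together with the description of the order along the identity component, this
shows that the solutions of \eqref{eq:system} form $H^0(S,D)$. By
\eqref{eq:D2}, we have $D^2=2Na-(N+1)\|T\|^2-N^2\chi$. Thus \eqref{eq:RR}
gives
\[
\dim_kH^0(S,D)\ge N(a+1)-\frac{(N+1)\|T\|^2+(N^2+N-2)\chi}{2}>0 ,
\]
which proves (1).

The choice of $a$ also gives $D^2\le(N-2)\chi$. If $P$ satisfies
\eqref{eq:ball}, then \eqref{eq:key} yields
\[
D\cdot P\le\frac N2\Bigl(\|P+T/N\|^2-\chi+\frac{N-2}{N^2}\chi\Bigr)<0 .
\]
Hence the irreducible curve $P$ is a component of the effective divisor
$\dv(f)+D$. Since $P\ne O$, its coefficient in $D$ is at most zero. Therefore
$f$ vanishes along $P$.
\end{proof}

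\begin{example}[Recovering two points from their sum]
Let $P,Q\in E(K)^0$ satisfy $\|P-Q\|^2<4\chi$. Take $N=2$ and $T=-(P+Q)$, and
suppose that $O,P,Q,T$ are distinct. Both $P$ and $Q$ satisfy
\eqref{eq:ball}. The function $f=f_0+f_2x+f_3y$, which is computed from $T$
alone, is therefore the equation of the chord through $P$ and $Q$.
\end{example}

\begin{theorem}\label{thm:narrow}
Let $E/k(t)$ be as above, and let $\Lambda\subseteq E(K)^0$. For
$0<\varepsilon<1$, the lattice $\Lambda$ can be list decoded to radius
$(1-\varepsilon)\sqrt\chi$ in time polynomial in the input and
$1/\varepsilon$.
\end{theorem}

\begin{proof}
After translating by a lattice vector, we may assume that the coordinates of
$w$ satisfy $|w_i|\le1$. Put
\[
N=\left\lceil\frac{1+\sqrt{rH/\chi}}{2\varepsilon}\right\rceil .
\]
The algorithm has four steps.
\begin{enumerate}
\item Compute $T$ by Lemma~\ref{lem:round}.
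\item Find a nonzero solution $f$ of the $k$-linear system \eqref{eq:system}.
\item Find the zeros of $f$ in $E(K)$, and adjoin $O$.
\item For each of these points, use the height pairing to compute the
coordinates of its orthogonal projection to $\Lambda\otimes\R$. Keep the
integral vectors that lie within the required distance of $w$.
\end{enumerate}
The numbers $N$, $\|T\|^2$, and $a$ are polynomially bounded, so each step
takes polynomial time by Subsection~\ref{subsec:comp}.

Every output vector belongs to the required list. Conversely, if
$P\in\Lambda$ and $\|P-w\|\le(1-\varepsilon)\sqrt\chi$, then
\[
\|P+T/N\|\le(1-\varepsilon)\sqrt\chi+\frac{\sqrt{rH}}{2N}
\le\Bigl(1-\frac1{2N}\Bigr)\sqrt\chi .
\]
Squaring gives \eqref{eq:ball}. By Proposition~\ref{prop:interp}, the point
$P$ is found in step (3).
\end{proof}

\begin{remark}
Half the designed distance corresponds to $\varepsilon=1-1/\sqrt2$. If the
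basis vectors have norm $2\chi$, then
$N=\lceil(1+\sqrt{2r})/(2-\sqrt2)\rceil$. For $r=128$, this gives $N=30$.
\end{remark}

\subsection{The General Decoder}

We now allow any base curve $X$, any $\chi\ge0$, and any lattice
$\Lambda\subseteq E(K)$. Let $\Phi_v$ be the image of $\Lambda$ in the
component group at $v$, and put
\[
\beta_v=\frac1{2|\Phi_v|}\sum_{\gamma\in\Phi_v}c_v(\gamma),
\qquad \beta=\sum_v\deg(v)\,\beta_v .
\]
Thus $\beta=0$ when $\Lambda\subseteq E(K)^0$. Let $\Sigma$ be a set,
possibly empty, of places of degree one at which $E$ has good reduction. For
each $v\in\Sigma$, suppose that a nonempty subset $L_v$ of the $k$-points of
the fibre is listed in the input. Put $\lambda=\sum_{v\in\Sigma}1/|L_v|$.

\begin{theorem}\label{thm:general}
Given $w\in\Lambda\otimes\Q$ and $\varepsilon>0$, one can list, in time
polynomial in the input and $1/\varepsilon$, all $P\in\Lambda$ such that
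\begin{equation}\label{eq:general}
\|P-w\|^2\le\chi-\beta+\lambda-\varepsilon,
\qquad P(v)\in L_v\quad(v\in\Sigma).
\end{equation}
In particular, Theorem~\ref{thm:narrow} holds for every elliptic curve with
$\chi>0$ over a global function field.
\end{theorem}

\begin{proof}
We translate $w$ by a lattice vector, and each $L_v$ by the reduction of that
vector, so that $|w_i|\le1$. Put $s=|\Sigma|$ and $\delta=[K:k(t)]$, and set
\[
C_1=2g+\chi+3s+2\delta,\qquad C_2=rH/4+24\chi .
\]
Let $N$ be the least integer greater than
$(C_1+2C_2+\chi+\lambda)/\varepsilon$.

\paragraph{The centre.}
Let $b_v$ be the average of the vectors $\omega_v(\gamma)$ for
$\gamma\in\Phi_v$, and put $b=\sum_vb_v$. For fixed $\gamma\in\Phi_v$,
averaging \eqref{eq:translate} over $\gamma'\in\Phi_v$ gives
\[
\|\omega_v(\gamma)-b_v\|^2
+\frac1{|\Phi_v|}\sum_{\gamma'}\|\omega_v(\gamma')-b_v\|^2
=2\deg(v)\beta_v .
\]
The first term is thus independent of $\gamma$, and so it equals
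$\deg(v)\beta_v$. Components over different places are orthogonal. Hence
\begin{equation}\label{eq:centre}
\|\hat P-(w,b)\|^2=\|P-w\|^2+\beta\qquad(P\in\Lambda).
\end{equation}

Choose $T$ by Lemma~\ref{lem:round}. Let $V$ be obtained by rounding down the
coefficients of $Nb+\omega(T)$. It is Galois-invariant. The remainder
$U=Nb+\omega(T)-V$ has at most $12\chi$ coefficients, all in $[0,1)$. Since
distinct components meet nonnegatively, $\|U\|^2\le24\chi$. The vector $z$ of
\eqref{eq:D} therefore satisfies $\|z-(w,b)\|^2\le C_2/N^2$. If $P$ satisfies
\eqref{eq:general}, then \eqref{eq:centre} and the triangle inequality give
\begin{equation}\label{eq:near}
\|\hat P-z\|^2
\le\chi+\lambda-\varepsilon+\frac{2\sqrt{C_2(\chi+\lambda)}}N+\frac{C_2}{N^2}
<\chi+\lambda-\frac{C_1}N .
\end{equation}

\paragraph{The interpolation space.}
Let $A$ be the least integer multiple of the polar divisor of $t$ for which
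the divisor $D$ of \eqref{eq:D} has $D^2>N^2\lambda+N(2g+\chi+s)$. By
\eqref{eq:D2}, its degree is polynomially bounded, and consecutive multiples
change $D^2$ by $2N\delta$. Hence
\begin{equation}\label{eq:small}
\frac{D^2}{2N}\le\frac{N\lambda+2g+\chi+s}2+\delta .
\end{equation}
Put $m_v=\lfloor N/|L_v|\rfloor$ for $v\in\Sigma$. For $\gamma\in\Phi_v$, let
$\Theta_{v,\gamma}$ be the component over $v$ met by the points of class
$\gamma$. Let $\mathcal F$ be the $k$-vector space consisting of $0$ and the
functions $f$ for which $Z_f=\dv(f)+D$ has
\begin{enumerate}
\item[(a)] nonnegative coefficient along every horizontal curve;
\item[(b)] nonnegative coefficient along $\Theta_{v,\gamma}$, for every place
$v$ and every $\gamma\in\Phi_v$;
\item[(c)] multiplicity at least $m_v$ at every point of $L_v$, for
$v\in\Sigma$.
\end{enumerate}
The elements of $H^0(S,D)$ satisfy (a) and (b). By \eqref{eq:RR}, this space
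has dimension greater than $(N^2\lambda+Ns)/2$. The number of linear
conditions imposed on it by (c) is at most
\[
\sum_{v\in\Sigma}|L_v|\,\frac{m_v(m_v+1)}2\le\frac{N^2\lambda+Ns}2 .
\]
Thus $\mathcal F\ne0$.

\paragraph{Vanishing at the nearby points.}
Let $0\ne f\in\mathcal F$, and let $P$ satisfy \eqref{eq:general}. By (a) and
(b), every curve with negative coefficient in $Z_f$ is disjoint from $P$. If
$P$ were not a component of $Z_f$, then (c) would give
$D\cdot P=Z_f\cdot P\ge\sum_vm_v\ge N\lambda-s$. On the other hand,
\eqref{eq:key}, \eqref{eq:near}, and \eqref{eq:small} give
\[
D\cdot P<\frac{N\lambda+2g+\chi+s}2+\delta+\frac{N\lambda-C_1}2=N\lambda-s .
\]
So $P$ is a component of $Z_f$, and either $P=O$ or $f(P)=0$.

\paragraph{Computing the interpolation space.}
At a bad place, $|\Phi_v|\le\max\{4,12\chi\}$. By adding generators
repeatedly and testing for nonsingular reduction, we list $\Phi_v$. This
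gives a representative $Q_\gamma\in\Lambda$ of each class, which is a sum of
at most $|\Phi_v|$ generators. The coefficient of $V$ along
$\Theta_{v,\gamma}$ is
\[
\bigl\lfloor\langle\omega_v(\gamma),Nb+\omega(T)\rangle/\deg(v)\bigr\rfloor ,
\]
and it is computed from $c_v$ by \eqref{eq:translate}.

Condition (a) says that $f$ has the form \eqref{eq:f} and that $f(T)=0$, with
the earlier convention if $T=O$. Condition (b) for $\gamma=0$ bounds the
valuations of the coefficients of $f$ in minimal coordinates at $v$. It
therefore confines every $f_n$ to a space $L(B)$, for a computable divisor
$B$ of polynomial degree. We take the coordinates of the $f_n$ in a basis of
$L(B)$ as unknowns.

For $\gamma\ne0$, let $\tau$ be translation by $Q_\gamma$. The order of $f$
along $\Theta_{v,\gamma}$ is the order of $f\circ\tau$ along the identity
component. The function $(x-x(Q_\gamma))^{N+1}(f\circ\tau)$ has no pole on $E$
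except $O$, so it is a polynomial in $x,y$. Its coefficients are computed by
the addition law and are $K$-linear in the $f_n$. Thus (b) is a list of lower
bounds on the valuations of explicit linear forms in the $f_n$.

For (c), we multiply $f$ by a local equation of $(N+1)O+\pi^*A$ at the point
$\xi\in L_v$, and expand the product in two local parameters. It must vanish
to order $m_v$ if $\xi\ne T(v)$, and to order $m_v+1$ if $\xi=T(v)$.

These conditions form a $k$-linear system of polynomial size. We find a
nonzero solution and proceed as in steps (3) and (4) of
Theorem~\ref{thm:narrow}. The conditions $P(v)\in L_v$ are checked in the
finite groups of points of the fibres.
\end{proof}

The first consequence goes beyond the squared radius $\chi$, at a cost in
time.

\begin{corollary}\label{cor:guess}
Let $\Lambda\subseteq E(K)^0$, and suppose that $j+1$ places of degree one
and of good reduction are given. Then $\Lambda$ can be list decoded to
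squared radius $\chi+j$ by at most $(4|k|)^{j+1}$ polynomial-time
computations.
\end{corollary}

\begin{proof}
Each of the $j+1$ fibres has at most $4|k|$ rational points. Apply
Theorem~\ref{thm:general} with $\varepsilon=1$ to every choice of one-point
sets $L_v$.
\end{proof}

Next let $E$ be the constant curve defined by an elliptic curve $E_0/k$, as
in the constructions of Gross~\cite{Gross}. Points are morphisms $X\to E_0$,
and $\|P\|^2=2\deg P$. Here $\chi=0$. A nonconstant morphism has degree at
least $\kappa=|X(k)|/|E_0(k)|$, so $2\kappa$ takes the role of the designed
norm.

\begin{corollary}
For a constant curve, $\Lambda$ can be list decoded to squared radius
$\kappa-\varepsilon$ in time polynomial in the input, $|k|$, and
$1/\varepsilon$.
\end{corollary}

\begin{proof}
Take $\Sigma=X(k)$ and $L_v=E_0(k)$ in Theorem~\ref{thm:general}.
\end{proof}

The last consequence applies to the full Mordell--Weil lattice. The radius
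has the same order as the lower bound for heights of Hindry and
Silverman~\cite{HS}.

\begin{corollary}
Suppose that $K=k(t)$ and that the $j$-invariant of $E$ is not a $p$th power.
Then every lattice $\Lambda\subseteq E(K)$ can be list decoded to squared
radius $\chi/36$ in polynomial time.
\end{corollary}

\begin{proof}
Let $d_v$ and $n_v$ be the exponents of the minimal discriminant and of the
conductor. We claim that
\begin{equation}\label{eq:local}
\frac{d_v}{12}-\beta_v\ge\frac{n_v}{36}-\frac{d_v}{432}.
\end{equation}
For type $\mathrm I_m$ with $m\ge1$, we have $d_v=m$, $n_v=1$, and
$\beta_v=\frac m{12}(1-|\Phi_v|^{-2})$. The left side is at least $1/(12m)$,
and $1/(12m)+m/432\ge1/36$.

For an additive fibre with $\ell+1$ components, Ogg's formula gives
$d_v=n_v+\ell$, and $n_v\ge2$. If $\ell=0$, then $\beta_v=0$ and the claim is
clear. Otherwise, the values of $c_v$ listed in Section~\ref{sec:prelim} give
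$\beta_v\le(\ell+2)/16$. The left side is then at least
$n_v/12-5/48\ge n_v/36$.

Let $\mathfrak n$ be the degree of the conductor. Summing \eqref{eq:local}
with weights $\deg(v)$ gives $\chi-\beta\ge(\mathfrak n-\chi)/36$. Under our
hypothesis, the inequality of Pesenti and Szpiro~\cite{PS} reads
$12\chi\le6(\mathfrak n-2)$. Hence $\chi-\beta\ge\chi/36+1/18$. Apply
Theorem~\ref{thm:general} with $\Sigma=\varnothing$ and $\varepsilon=1/18$.
\end{proof}

\section{The Lattices of Elkies, Shioda, and Leterrier}\label{sec:dense}

\paragraph{Parameters.}
The three families are the narrow Mordell--Weil lattices of the following
curves over $\F_{q^2}(t)$. The constants $a_6$ and $b$ are chosen as in
\cite{E1} and \cite{Let}.
\[
\begin{array}{llll}
\text{Elkies \cite{E1}:}& y^2+y=x^3+t^{q+1}+a_6, & q=2^n, & r=2q;\\[2pt]
\text{Shioda \cite{Sh2}:}& y^2=x^3+t^{q+1}+1, & q=p\equiv5\ (\mathrm{mod}\ 6),
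& r=2q-2;\\[2pt]
\text{Leterrier \cite{Let}:}& y^2=x^3+bx+t^{q+1}, & q=3^n, & r=2q.
\end{array}
\]
In each case $\chi=\lceil(q+1)/6\rceil$. There is at most one reducible
fibre. It has type $\mathrm I_0^*$ in the first family when $n$ is odd, and
type $\mathrm{IV}$ in the third. Put $c=4$ and $c=3$ in these two cases, and
$c=1$ otherwise. The cited papers obtain the bound
\begin{equation}\label{eq:det}
\det\Lambda\le c\,q^{2\chi-2}
\end{equation}
on the Gram determinant from the formula of Birch and Swinnerton-Dyer, which
is a theorem for these curves.

The ranks are the largest allowed by the Shioda--Tate formula and the second
Betti number $12\chi-2$. By \eqref{eq:shioda}, the groups $E(\bar k(t))$ are
torsion-free. Hence the Galois group of $\bar k/k$ acts trivially on them,
and extending the constant field does not change the lattices.

Table~\ref{tab:dense} lists some members of the families. Its density column
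bounds the centre density $\Delta=(\chi/2)^{r/2}/\sqrt{\det\Lambda}$ of the
packing by balls of squared radius $\chi/2$, using \eqref{eq:det}. The decoder
corrects every error inside these balls, and list decodes to any squared
radius below $\chi$.

\begin{table}[htbp]
\centering\small
\begin{tabular}{lrrrrr}
\toprule
Family & $q$ & $r$ & $\chi$ & $\log_2\Delta\ge$ & Barnes--Wall\\
\midrule
Leterrier & 27 & 54 & 5 & 15.88 & \\
Shioda & 41 & 80 & 7 & 40.14 & \\
Shioda & 53 & 104 & 9 & 67.01 & \\
Elkies & 64 & 128 & 11 & 97.40 & 64\\
Leterrier & 81 & 162 & 14 & 144.18 & \\
Elkies & 128 & 256 & 22 & 294.80 & 192\\
Leterrier & 243 & 486 & 41 & 741.10 & \\
Elkies & 256 & 512 & 43 & 797.12 & 512\\
Elkies & 512 & 1024 & 86 & 2012.24 & 1280\\
\bottomrule
\end{tabular}
\caption{Dense lattices covered by Theorem~\ref{thm:narrow}. The last column
is the binary logarithm of the centre density of the Barnes--Wall lattice of
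the same rank.}
\label{tab:dense}
\end{table}

\paragraph{The size of a basis.}
The running time depends on the degrees of the basis points. The next
proposition shows that these can be taken polynomial in the rank.

\begin{proposition}\label{prop:short}
Each lattice of Shioda or Leterrier has a basis of vectors of norm at most
$r^5$. Given such a basis, it can be list decoded to radius
$(1-\varepsilon)\sqrt\chi$ in time polynomial in $r$, $1/\varepsilon$, and
the length of the target.
\end{proposition}

\begin{proof}
We first give a group of isometries for which every nonzero invariant
subspace of $\Lambda\otimes\R$ has dimension at least $r/2$. We may work over
$\bar k$.

The binary forms $t^{p+1}+s^{p+1}$ and $t^ps-ts^p$ are equivalent over
$\bar k$. So Shioda's surface is isomorphic to $y^2=x^3+t^p-t$. It has the
automorphisms
\[
(t,x,y)\longmapsto(\alpha^6t+e,\ \alpha^2x,\ \alpha^3y),
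\qquad \alpha^6\in\F_p^\times,\quad e\in\F_p .
\]
A point fixed by the translations comes from $y^2=x^3+s$ over $\bar k(s)$,
where $s=t^p-t$. This is a rational elliptic surface with a fibre of type
$\mathrm{II}^*$, so its rank is zero. The complexification of a nonzero
invariant subspace thus contains a nontrivial character of $\F_p$. It then
contains all $p-1=r/2$ of them.

For Leterrier's surface, consider the automorphisms
\[
(t,x,y)\longmapsto(t+e,\ x-h(t),\ y),\qquad
h^3+bh=(t+e)^{q+1}-t^{q+1}.
\]
By van der Geer and van der Vlugt~\cite{GV}, the pairs $(e,h)$ form an
extraspecial group of order $3q^2$, whose centre is given by $e=0$. The
centre acts on $E$ through an automorphism $\zeta$ with $1+\zeta+\zeta^2=0$,
so it fixes no nonzero vector. Every irreducible complex representation that
is nontrivial on the centre has dimension $q=r/2$.

Now let $\lambda_1\le\cdots\le\lambda_r$ be the successive minima of
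$\Lambda$, as lengths. The vectors shorter than $\lambda_r$ span a proper
invariant subspace. Its orthogonal complement has dimension at least $r/2$,
so at least $r/2$ of the minima equal $\lambda_r$. Since $\lambda_1\ge1$,
Minkowski's second theorem and \eqref{eq:det} give
\[
\lambda_r^{\,r}\le\prod_i\lambda_i^2\le r^r\det\Lambda\le r^{2r}.
\]
Every lattice has a basis of vectors of norm at most $r\lambda_r^2$, which is
at most $r^5$ here. The last assertion follows from
Theorem~\ref{thm:narrow}, since $p\le r$.
\end{proof}

\section{Explicit Bases in Characteristic 2}\label{sec:basis}

Let $q=2^n$, and let $\Lambda_q$ be Elkies's lattice of rank $r=2q$. Over
$\bar k=\overline{\F}_2$ the constant $a_6$ can be removed. Thus $\Lambda_q$
is the narrow subgroup of $M=E(\bar k(t))$, where
\[
E:\quad y^2+y=x^3+t^{q+1}.
\]

\begin{theorem}\label{thm:elkies}
A basis of $\Lambda_q$ and its Gram matrix can be computed deterministically
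in time $q^{O(1)}$. For $0\le j<q$, the lattice can be list decoded to
squared radius $\lceil(q+1)/6\rceil+j$ in deterministic time $q^{O(j+1)}$
times a polynomial in the length of the target.
\end{theorem}

\subsection{A Sublattice of Finite Index}

We follow Elkies's description of $M$ \cite{E1,E3}. Let $C$ be the smooth
projective curve $u^2+u=t^{q+1}$, and let $E_0$ be the supersingular elliptic
curve $Y^2+Y=X^3$. The rule $(x,y)\mapsto(x,y+u)$ identifies $M$ with the
group of morphisms $C\to E_0$ modulo constants. Under this identification,
$\|P\|^2=\deg x(P)$. The ring $\End(E_0)$ acts on $M$. It is the Hurwitz
order, and it has a $\Z$-basis of four automorphisms defined over $\F_4$.

Put $s=t+t^2+t^4+\cdots+t^{q/2}$, and let
\[
\mathcal B=\{b\in\F_q:\Tr_{\F_q/\F_2}(b)\equiv n+1\pmod 2\}.
\]
For each $b\in\mathcal B$, choose $e_b$ with $e_b^4+e_b=b^2$. The following
lemma makes explicit the splitting of the Jacobian of $C$ into elliptic
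curves, which is known from \cite{GV,E1}.

\begin{lemma}\label{lem:points}
For each $b\in\mathcal B$, there is a point $Q_b\in M$ with $x(Q_b)=s+e_b$
and with coordinates in $\F_{q^8}[t]$. The sum
$M_0=\sum_{b\in\mathcal B}\End(E_0)Q_b$ is direct, and
$(q/2)M\subseteq M_0$.
\end{lemma}

\begin{proof}
Write $\equiv$ for congruence modulo $\{h^2+h:h\in\bar k[t]\}$. Since
$s^2+s=t^q+t$,
\[
s^3=s^2+st^q+st
\equiv nt+\sum_{i=1}^{n}t^{1+2^i}+\sum_{i=0}^{n-1}t^{1+2^i}
\equiv t^{q+1}+(n+1)t .
\]
Also $bs\equiv\Tr(b)\,t$ for $b\in\F_q$. Hence, for $b\in\mathcal B$,
\[
(s+e_b)^3\equiv s^3+(e_b^{1/2}+e_b^2)s=s^3+bs\equiv t^{q+1}.
\]
So $(s+e_b)^3+t^{q+1}=y_b^2+y_b$ for a polynomial $y_b$, and we put
$Q_b=(s+e_b,y_b)$. The Frobenius map of $\F_{q^2}$ moves $e_b$ by an element
of $\F_4$, so $e_b\in\F_{q^4}$. The polynomial $y_b$ is determined up to
adding $1$, so its coefficients lie in $\F_{q^8}$.

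The morphism $Q_b$ identifies $\bar k(E_0)$ with a subfield $K_b$ of
$\bar k(C)$. This subfield is the Artin--Schreier extension of $\bar k(s)$
defined by $s^3+bs$. The $q/2$ polynomials $s^3+bs$ span an $\F_2$-space of
order $q$, whose other elements are the $b's$ with $\Tr(b')=0$. Its nonzero
elements have odd degree in $s$. The compositum of the $K_b$ is therefore
Galois over $\bar k(s)$, with group $G\cong(\Z/2\Z)^n$. Since
$[\bar k(C):\bar k(s)]=q$, the compositum is $\bar k(C)$. Every quadratic
subextension is either one of the $K_b$ or a rational function field.

The group $G$ acts on $\End(E_0)Q_b$ through the quadratic character that
defines $K_b$. These characters are distinct and $M$ is torsion-free, so the
sum is direct.

For a subgroup $J\subseteq G$, put $S_J=\sum_{\sigma\in J}\sigma$. There are
$q-1$ subgroups of index two, and each nonidentity element lies in $q/2-1$ of
them. Thus, in $\Z[G]$,
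\[
\frac q2=\sum_{[G:J]=2}S_J-\Bigl(\frac q2-1\Bigr)S_G .
\]
For $P\in M$, the morphism $S_JP$ factors through $C/J$. If $C/J$ is
rational, then $S_JP$ is constant, and hence zero in $M$. If $C/J$ has
function field $K_b$, then $S_JP\in\End(E_0)Q_b$. It follows that
$(q/2)P\in M_0$.
\end{proof}

\subsection{Division by Frobenius}

The Frobenius endomorphism of $E_0$ acts on $M$ by
\[
\varphi(x,y)=(x^2,\ y^2+t^{q+1}),\qquad \varphi^2=-2 .
\]
Define $\partial(x,y)=dx/dt$ and $\partial(O)=0$. This map is additive,
because $\partial(P)\,dt$ is the pullback of the invariant differential $dX$
of $E_0$. Elkies showed that its kernel is $\varphi M$
\cite[Theorem~2]{E1}. Explicitly, if $dx/dt=0$, then $x$ is a square, and so
is $y+t^{q+1}=y^2+x^3$. In that case
\begin{equation}\label{eq:sqrt}
\varphi^{-1}(x,y)=\bigl(x^{1/2},\ (y+t^{q+1})^{1/2}\bigr).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:elkies}]
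We compute over $k=\F_{q^8}$. Applying the four basic automorphisms to the
points $Q_b$ gives a basis $R_1,\ldots,R_r$ of $M_0$, with $\|R_i\|^2=q/2$.
In this basis, $\varphi$ is block diagonal with a fixed $4\times4$ block.
Define
\[
M_{h+1}=\{P\in M:\varphi P\in M_h\}=\varphi^{-1}(M_h\cap\ker\partial).
\]
Each $M_h$ contains $M_0$. Since $\varphi^{2n-2}=\pm q/2$,
Lemma~\ref{lem:points} gives $M_{2n-2}=M$.

We keep a basis $B_1,\ldots,B_r$ of $M_h$, both as points and as coordinate
vectors with respect to the $R_i$. The coordinate matrix is kept in Hermite
normal form. Since $M_0\subseteq M_h\subseteq(2/q)M_0$, its entries lie in
$[0,1]$ and have denominators dividing $q/2$. Hence $\|B_i\|^2\le r^2q/2$,
independently of $h$.

Linear algebra over $\F_2$ on the rational functions $\partial(B_i)$ gives
generators of $M_h\cap\ker\partial$. We apply the inverse of the matrix of
$\varphi$ and take the Hermite normal form. This gives the coordinates of a
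basis of $M_{h+1}$.

It remains to compute the points. If $P$ is a new basis vector, then
$\varphi P\in M_h$ has bounded coordinates. Since $(q/2)B_i\in M_0$, we can
write
\[
\varphi P=\sum_im_iB_i+\sum_il_iR_i,
\qquad m_i,l_i\in\Z,\quad 0\le m_i<q/2,\quad l_i=O(rq).
\]
Thus $\varphi P$ is computed by polynomially many additions of points of
polynomial norm, and $P$ is given by \eqref{eq:sqrt}. All coordinates remain
in $k(t)$, because $k$ is perfect. After $2n-2$ rounds we have a basis of
$M$.

The only bad fibre is at infinity, and its component group has order at most
$4$. The lattice $\Lambda_q$ is the kernel of the map from $M$ to this group.
Its Hermite basis in terms of the basis of $M$ has coefficients at most $4$,
so its points and Gram matrix are computed in polynomial time. Finally, every
finite place of degree one has good reduction. The assertion on decoding
therefore follows from Corollary~\ref{cor:guess}.
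\end{proof}

\section{Conclusion}

We have shown that narrow Mordell--Weil lattices over global function fields,
given by a basis of points, can be list decoded in polynomial time almost to
$1/\sqrt2$ times their designed distance. This covers the record packings of
Elkies, Shioda, and Leterrier. For the first family the basis is also
computed in polynomial time. For the other two we have only proved that a
basis of polynomial size exists. The algorithms have not been implemented,
and we have not optimized their exponents.

Our radius is measured against the designed norm. That norm is the true
minimum of $\Lambda_{64}$, and Elkies~\cite{E3} asks whether this is so for
every $q$. The main question left by our results is whether these lattices
can be list decoded in polynomial time to squared radius $(1+\eta)\chi$ for
some fixed $\eta>0$, as the Barnes--Wall lattices can be decoded beyond
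\eqref{eq:rankin}. It would also be interesting to treat Jacobians of higher
dimension.

\end{document}
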